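\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\XX}{\mathcal X}
\newcommand{\VV}{\mathcal V}
\newcommand{\NN}{\mathcal N}
\newcommand{\HH}{\mathcal H}
\newcommand{\II}{\mathcal I}
\newcommand{\EE}{\mathcal E}
\newcommand{\BB}{\mathcal B}
\newcommand{\DD}{\mathcal D}
\newcommand{\Syn}{\mathcal S}
\newcommand{\law}{\mathscr D}
\newcommand{\dd}{\mathrm d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\Lip}{Lip}
\theoremstyle{plain}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
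\numberwithin{equation}{section}

\begin{document}
\title{Unique ergodicity and exponential mixing for the Navier--Stokes system in the plane with space-time white noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the damped Navier--Stokes system on $\R^2$ driven by space-time white noise, a force that is equally strong at every point. For all values of the viscosity, the damping and the noise amplitude, and for any mildly decaying deterministic force, we prove that there is exactly one stationary measure among solutions with finite local moments. Translation invariance is not assumed. Without deterministic force, every solution with bounded local moments converges to the energy--enstrophy Gibbs measure at any exponential rate below the damping coefficient, which is optimal. Thus the system has no phase transition at any Reynolds number.

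The proof never compares two trajectories. We embed the flow into a system of diffusions indexed by scale and position, and prove a closed linear inequality for a weighted sum of conditional relative entropies. The weights prevent entropy from entering a bounded region from spatial infinity, from small scales, or from large scales.

\medskip\noindent
{\bf AMS subject classifications:} 35Q30, 35R60, 37A25, 60H15, 60H17

\medskip\noindent
{\bf Keywords:} Stochastic Navier--Stokes system, homogeneous noise, infinite volume, unique ergodicity, relative entropy
\end{abstract}

\tableofcontents

\section{Introduction}

The ergodic theory of the randomly forced two-dimensional Navier--Stokes (NS) system is well developed in bounded domains \cite{HM06,KS12}. The survey \cite{KS17} asked how much of it survives in unbounded ones. For the damped system in the plane, Nersesyan and Zhao \cite{NZ24} proved uniqueness of the stationary measure and polynomial mixing when the noise has finite energy and decays at infinity. In that situation the distant fluid is nearly at rest, and a coupling can be built on finitely many modes.

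Statistical hydrodynamics is mostly concerned with forces whose law is the same at all points. The solutions then have infinite energy, and the cost of a coupling grows with the volume. A phase transition also becomes conceivable: influence from infinity might sustain several stationary measures, although each periodic version of the system has only one. We are not aware of any uniqueness theorem in the literature for the NS system with a noise that does not decay. Here we prove one for space-time white noise, with no smallness assumption.

\subsection{The main result}

We study the system
\begin{equation}\label{NS}
\partial_tu+(u\cdot\nabla)u-\nu\Delta u+au+\nabla p=h+\sqrt2\,\dot W,\qquad \diver u=0,\qquad x\in\R^2.
\end{equation}
Here $a,\nu>0$, the force $h$ belongs to the space $H$ of divergence-free fields in $L^2(\R^2;\R^2)$, and $W$ is a cylindrical Wiener process in $H$. This is the equation of \cite{NZ24} with all noise coefficients equal. Fixing the amplitude is no restriction, since the substitution $u\mapsto\theta u(\theta t,x)$ multiplies it by $\theta^{3/2}$ and multiplies $a,\nu$ by $\theta$. The role of the Reynolds number is played by $\nu^{-1}a^{-1/2}$.

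Let $\Pi$ be the Leray projector, $A:=a-\nu\Delta$, and $\la x\ra:=(1+|x|^2)^{1/2}$. The phase space $\XX$ is the Hilbert space of divergence-free tempered distributions with
\[
\|u\|_\XX:=\|\la x\ra^{-3}(1-\Delta)^{-1}u\|_{L^2}<\infty .
\]
The \emph{Gibbs measure} $\mu$ is the centred Gaussian measure on $\XX$ with covariance $A^{-1}\Pi$. Its samples just fail to be functions, so the nonlinearity has to be defined as a limit.

Fix a smooth radial function $\chi$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$, and set $S_k:=\chi(2^{-k}D)$ for $k\in\Z$. Let $c_k\mathrm{Id}$ be the covariance matrix of $S_ku(x)$ under $\mu$. Let $\VV$ be the space of divergence-free Schwartz fields whose Fourier transform has compact support in $\R^2\setminus\{0\}$. We write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$.

\begin{definition}\label{def}
A \emph{tempered solution} of \eqref{NS} is a progressively measurable $\XX$-valued process $u$, on some filtered probability space carrying $W$, with the following properties.
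\begin{itemize}
\item[(a)] For each $t$, the fields $S_ku(t)\otimes S_ku(t)-c_k\mathrm{Id}$ converge as $k\to\infty$ to a random distribution $F(t)$. The convergence holds in every $L^p(\Omega)$, $p<\infty$, after pairing with a Schwartz function.
\item[(b)] For all $p,T<\infty$ and $\delta>0$ there is $C$ such that
\[
\|S_ku(t,x)\|_p+\|S_kF(t,x)\|_p\le C\,(2^k\la x\ra)^\delta,\qquad k\ge0,\ x\in\R^2,\ t\le T.
\]
\item[(c)] For each $\phi\in\VV$,
\[
\dd\la u,\phi\ra=\big(-\la u,A\phi\ra+\la F,\nabla\phi\ra+\la h,\phi\ra\big)\dd t+\sqrt2\,\la\dd W,\phi\ra .
\]
\item[(d)] For each $t$, we have $S_{-k}(u(t)-e^{-tA}u(0))\to0$ as $k\to\infty$, in probability after pairing with a Schwartz function.
\end{itemize}
The solution is \emph{uniformly tempered} if the constants in (b) do not depend on $T$. A probability measure on $\XX$ is \emph{stationary} if it is the law of $u(t)$ for all $t\ge0$, for some tempered solution $u$.
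\end{definition}

Conditions (a) and (b) hold for solutions of Da Prato--Debussche type \cite{DD02}, that is, for $u=z+v$ with $z$ the stationary solution of the linear problem and $v$ a remainder whose local H\"older norms have bounded moments of all orders. Condition (d) is automatic for mild solutions. It forbids a pressure gradient imposed from infinity, and it cannot be dropped: if $\bar u$ is a stationary solution with $h=0$, then $\mathbf c+\bar u(t,x-t\mathbf c)$ is stationary and satisfies (a)--(c) for every $\mathbf c\in\R^2$.

\begin{maintheorem}
Let $a,\nu>0$ be arbitrary, and let $h\in H$ satisfy $\la x\ra^{1/4}h\in L^2$.
\begin{itemize}
\item[\rm(i)] The system \eqref{NS} has exactly one stationary measure $\mu_h$. It is equivalent to $\mu$, and $\mu_0=\mu$.
\item[\rm(ii)] Let $h=0$. For every uniformly tempered solution $u$ and every $c<a$, there is $C$ such that
\[
\Big|\E f(u(t))-\int_\XX f\,\dd\mu\Big|\le C\Lip(f)\,e^{-ct},\qquad t\ge0,
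\]
for all Lipschitz functions $f:\XX\to\R$.
\item[\rm(iii)] For general $h$, there are $C,c>0$ with the following property. For each probability density $f\in L^2(\mu)$, a tempered solution with initial law $f\mu$ exists, is unique in law, and satisfies
\[
\|\law(u(t))-\mu_h\|_{\rm var}\le Ce^{-ct}\|f\|_{L^2(\mu)},\qquad t\ge0.
\]
\end{itemize}
\end{maintheorem}

In (i) and (ii), the laws are not assumed to be translation invariant, to be absolutely continuous with respect to $\mu$ even locally, or to arise from a particular approximation. For $h\ne0$, the measure $\mu_h$ is a non-equilibrium steady state, for which we know no formula.

The rate in (ii) does not depend on $\nu$, and it cannot exceed $a$. Indeed, the Galilean image $e^{-at}\mathbf c+\bar u(t,x-a^{-1}(1-e^{-at})\mathbf c)$ of a stationary solution is uniformly tempered and has mean $e^{-at}\mathbf c$.

The result has two limitations. The proof uses that the noise is white, so uniqueness for a general smooth homogeneous noise remains open. Also, we construct solutions only for the initial laws in (iii). Assertion (ii) covers every solution with bounded local moments, but we do not prove that such a solution starts from every deterministic initial condition.

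\subsection{Literature review and the scheme of the proof}

Stationary measures for the NS system in unbounded domains were constructed in \cite{BL06}. Uniqueness and mixing were proved in \cite{N22} for bounded noise and in \cite{NZ24} for white-in-time noise. Recently, Zhao \cite{Z26} treated initial data of infinite energy in a pipe and outlined the extension to the plane. In all these works the noise has finite energy. For homogeneous noise, the known uniqueness theorems in fluid models concern Burgers-type equations \cite{BCK14,BL19,DGR21} and depend on their scalar structure.

On the torus, the NS system with space-time white noise was studied in \cite{AC90,DD02,D03,AF04,ZZ17,HR24}, where invariance of the Gaussian measure, well-posedness and ergodicity were established. Stationary solutions of a hyperviscous version were studied in \cite{GT20}.

The closest results in infinite volume concern the $\varphi^4$ dynamics. Bauerschmidt, Dagallier and Weber \cite{BDW25} proved uniqueness of the invariant measure in two dimensions above the critical temperature, and Duch, Hairer, Yi and Zhao \cite{DHYZ25} proved it in three dimensions at high temperature. The argument of \cite{BDW25} compares the solution pathwise with a periodic one. This is ill suited to \eqref{NS}: because of the pressure, the periodisation error decays only algebraically with the period, and the flow may amplify it exponentially in time.

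We use instead the relative entropy of finite blocks of coordinates. For lattice systems, this method goes back to Holley and Stroock \cite{HS77}; see also \cite{Fr82,FFL94,RV96}. The idea of bounding the influence of unobserved variables by conditional entropies through a transport inequality is central to Lacker's work on propagation of chaos \cite{La23}. In \eqref{NS}, the interaction is quadratic, non-local and singular, and it couples all scales. We deal with this in three steps.

First, we expand the solution in a tight wavelet frame and add an independent Gaussian process to fill the redundancy. In the resulting coordinates, $\mu$ becomes a product of standard Gaussians, the linear part does not mix scales, and \emph{every} finite truncation of the nonlinearity preserves the Gaussian measure. The entropy of a block can therefore grow only through its interaction with the other coordinates.

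Second, we order the coordinates and expand this interaction by conditioning on the past in that order. After clipping one factor in each quadratic term, we bound it linearly by the conditional entropies of the outside coordinates.

Third, we average over all initial segments of the order with suitable weights. At intermediate scales, the weights vary slowly in space, and the interaction becomes a small commutator. At small scales it is dominated by the viscosity. At large scales it is small because the nonlinearity is a divergence. For any $a$ and $\nu$, the total is absorbed by the dissipation once the intermediate range is wide enough.

Section~\ref{S2} contains the construction and the statement of the key inequality, Theorem~\ref{key}. That theorem is proved in Sections~\ref{S3} and~\ref{S4}, and the Main Theorem is deduced in Section~\ref{S5}. The Appendix constructs a stationary solution for $h=0$.

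\subsubsection*{Notation}

We write $\law(\xi)$ for the law of $\xi$, $\|\cdot\|$ for the $L^2(\R^2)$ norm, and $\NN$ for the standard Gaussian measure in any dimension, finite or countable. We set $j_+:=j\vee0$. The constants implicit in $\lesssim$ depend only on $a,\nu$ and the fixed cut-off functions. Those in $\lesssim_u$ may also depend on $h$, on the exponents involved, and on the constants in (b) for the time interval considered. For a uniformly tempered solution, they are independent of time. The exponent $\delta>0$ is arbitrarily small and may change from line to line.

\section{Construction of a lattice extension}\label{S2}

\subsection{A tight frame}

Take a real radial function $\psi$ whose Fourier transform $\hat\psi$ is smooth, is supported in $\{\frac12\le|\xi|\le2\}$, and satisfies $\sum_j\hat\psi(2^{-j}\xi)^2=1$ for $\xi\neq0$. Put $e:=\nabla^\perp|\nabla|^{-1}\psi$ and $\LL:=\Z\times\Z^2$. For $\alpha=(j,n)\in\LL$, define
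\begin{gather*}
e_\alpha(x):=2^je(2^jx-n),\qquad e_\alpha^\pm:=A^{\pm1/2}e_\alpha,\qquad x_\alpha:=2^{-j}n,\\
\lambda_j:=1+4^j,\qquad\la\alpha\ra:=2^{|j|}\la x_\alpha\ra,\qquad \eta_\alpha(x):=2^j\la2^j(x-x_\alpha)\ra^{-10}.
\end{gather*}
We call $j$ the level of $\alpha$. Throughout, $\alpha=(j,n)$, $\beta=(i,n')$, and $\gamma$ has level $l$.

Since $\hat\psi$ is supported in $(-\pi,\pi)^2$, Parseval's identity for Fourier series gives
\begin{equation}\label{frame}
\sum_n\la\phi,e_{(j,n)}\ra^2=\|\hat\psi(2^{-j}D)\Pi\phi\|^2,\qquad \sum_\alpha\la\phi,e_\alpha\ra e_\alpha=\Pi\phi .
\end{equation}
This is the frame of Frazier and Jawerth \cite{FJ90}, adapted to divergence-free fields. By scaling, uniformly in $k$,
\begin{equation}\label{loc}
|e^+_\alpha|+2^{-j}|\nabla e^+_\alpha|\lesssim\lambda_j^{1/2}\eta_\alpha,\qquad |S_ke^-_\alpha|\lesssim\lambda_j^{-1/2}\eta_\alpha .
\end{equation}
Similarly, $|(1-\Delta)^{-1}e^-_\alpha|\lesssim\lambda_j^{-3/2}\eta_\alpha$, which gives
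\begin{equation}\label{Xnorm}
\|e^-_\alpha\|_\XX\lesssim 8^{-j}\la x_\alpha\ra^{-3}\quad(j\ge0),\qquad\|e^-_\alpha\|_\XX\lesssim2^j\la n\ra^{-3}\quad(j<0).
\end{equation}
In particular, $\sum_\alpha\la\alpha\ra^{1/10}\|e^-_\alpha\|_\XX<\infty$. We set $\Syn(y):=\sum_\alpha y_\alpha e^-_\alpha$. By \eqref{frame}, the image of $\NN$ under $\Syn$ is $\mu$.

Let $\vartheta$ be a smooth, even, positive, $(2\pi\Z)^2$-periodic function equal to $|\xi|^2$ on the support of $\hat\psi$. Let $\Lambda$ be the symmetric matrix on $\LL$ that does not couple different levels and acts on level $j$ as the convolution with symbol $a+\nu4^j\vartheta$. Then $Ae_\alpha=\sum_\beta\Lambda_{\alpha\beta}e_\beta$, and
\begin{equation}\label{Lam}
\Lambda\ge a,\qquad\Lambda\gtrsim\operatorname{diag}(\lambda_j),\qquad|\Lambda_{\alpha\beta}|\lesssim\mathbb I_{\{i=j\}}4^j\la n-n'\ra^{-10}\quad(\alpha\ne\beta).
\end{equation}
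By \eqref{frame}, the Gram matrix $P=(\la e_\alpha,e_\beta\ra)$ is an orthogonal projection in $\ell^2(\LL)$. Moreover, $\Lambda P=P\Lambda=(\la e^+_\alpha,e^+_\beta\ra)$.

\subsection{The lattice equation}

Define
\[
T^k_{\alpha\beta\gamma}:=\tfrac12\la S_ke^-_\beta\otimes S_ke^-_\gamma+S_ke^-_\gamma\otimes S_ke^-_\beta,\nabla e^+_\alpha\ra ,
\]
and let $T_{\alpha\beta\gamma}$ be its value for large $k$. By the Fourier supports, these numbers vanish unless each of the three levels exceeds the maximum of the other two by at most $3$. For a finite set $J\subset\LL$, let
\[
G^J_\alpha(y):=\sum_{\beta,\gamma\in J}T_{\alpha\beta\gamma}(y_\beta y_\gamma-\delta_{\beta\gamma}),\qquad\alpha\in J,\ y\in\R^J.
\]

\begin{lemma}\label{liouville}
We have $\diver G^J(y)=\la y,G^J(y)\ra$, and this function is linear in $y$.
\end{lemma}

\begin{proof}
If $v=\sum_Jy_\beta e^-_\beta$, then $Av=\sum_Jy_\alpha e^+_\alpha$. Conservation of energy and enstrophy gives
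\[
\sum T_{\alpha\beta\gamma}y_\alpha y_\beta y_\gamma=-\la(v\cdot\nabla)v,av-\nu\Delta v\ra=0 .
\]
Hence $T_{\alpha\beta\gamma}+T_{\beta\gamma\alpha}+T_{\gamma\alpha\beta}=0$, and
\[
\la y,G^J(y)\ra=-\sum_{\alpha,\gamma}T_{\gamma\alpha\alpha}y_\gamma=2\sum_{\alpha,\gamma}T_{\alpha\alpha\gamma}y_\gamma=\diver G^J(y).\qedhere
\]
\end{proof}

Let $u$ be a tempered solution. To remove the largest scales of the initial condition, we set
\[
U(t):=e^{-tA}S_0u(0).
\]
When $\law(u(0))=\mu$, we also allow the choice $U:=0$. Let $Z^0$ be a stationary solution of $\dd Z^0=-\Lambda Z^0\dd t+\dd M^0$, where $M^0$ is a Brownian motion in $\R^\LL$ with covariance $2\Lambda$. We take $Z^0$ independent of the original filtration and enlarge the filtration accordingly. The \emph{lattice extension} of $u$ is the process
\[
X_\alpha(t):=\la u(t)-U(t),e^+_\alpha\ra+Z_\alpha(t),\qquad Z:=(1-P)Z^0 .
\]
If $\law(u(0))=\mu$ and $U=0$, then $X(0)$ has covariance $P+(1-P)$, so its law is $\NN$.

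\begin{lemma}\label{lattice}
We have $\|X_\alpha(t)\|_p\lesssim_u\la\alpha\ra^\delta$ for all $p<\infty$, and $u(t)=U(t)+\Syn(X(t))$. Furthermore,
\begin{equation}\label{SDE}
\dd X_\alpha=\big(-(\Lambda X)_\alpha+N_\alpha+b_\alpha\big)\dd t+\dd M_\alpha .
\end{equation}
Here $M$ is a Brownian motion with covariance $2\Lambda$, $b_\alpha=\la h,e^+_\alpha\ra+b^U_\alpha$, and
\begin{gather}
N_\alpha=\lim_{k\to\infty}\sum_{\beta,\gamma}T^k_{\alpha\beta\gamma}(X_\beta X_\gamma-\delta_{\beta\gamma})\quad\text{in }L^2(\Omega),\label{N}\\
\|N_\alpha\|_2+\|b_\alpha\|_2\lesssim_u\lambda_j^{1/2}\la\alpha\ra^\delta,\qquad\|b^U_\alpha(t)\|_2\lesssim_u\lambda_j^{1/2}\la\alpha\ra^\delta(1+t)e^{-at}.\label{Nb}
\end{gather}
If $U=0$, then $b^U=0$.
\end{lemma}

\begin{proof}
\emph{Step 1: moments.} Let $\tilde u:=u-U$. By (b),
\begin{equation}\label{U}
\|U(t,x)\|_p\lesssim_ue^{-at}(1+t)^\delta\la x\ra^\delta .
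\end{equation}
For $j\ge0$, the bound on $X_\alpha$ follows from (b) and \eqref{loc}, because $e^+_\alpha=S_{j+1}e^+_\alpha$ is bounded in $L^1$. For $j<0$, put $\phi_s:=e^{-sA}e^+_\alpha$ and use Duhamel's formula:
\[
\la\tilde u(t),e^+_\alpha\ra=\la\tilde u(0),\phi_t\ra+\int_0^t\big(\la F(s),\nabla\phi_{t-s}\ra+\la h,\phi_{t-s}\ra\big)\dd s+\sqrt2\int_0^t\la\phi_{t-s},\dd W\ra .
\]
The first term vanishes if $U=e^{-tA}S_0u(0)$, and it is Gaussian with bounded variance if $U=0$. The other terms are $\lesssim_u\la\alpha\ra^\delta$ in $L^p$, since $\|\phi_s\|\lesssim e^{-as}$, $|\nabla\phi_s|\lesssim e^{-as}2^j\eta_\alpha$ and $\int2^j\eta_\alpha\lesssim1$.

\emph{Step 2: reconstruction.} For a Schwartz field $\phi$, the sequence $(\la e^-_\beta,\phi\ra)_\beta$ lies in the range of $P$. Hence $\Syn(Z)=0$. By \eqref{frame}, the distributions $\tilde u$ and $\Syn(X)$ agree on test functions with compact Fourier support away from the origin, so they differ by a polynomial. As $k\to\infty$, we have $S_{-k}\Syn(X)\to0$ by Step~1. We also have $S_{-k}\tilde u(t)\to0$, by (d) and because this holds at $t=0$. The polynomial therefore vanishes.

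\emph{Step 3: the equation.} Condition (c) gives \eqref{SDE} with
\[
M_\alpha=\sqrt2\la W,e^+_\alpha\ra+((1-P)M^0)_\alpha,\qquad N_\alpha:=\la F,\nabla e^+_\alpha\ra-b^U_\alpha,
\]
where we define
\[
b^U_\alpha:=\la U\otimes S_ku+S_ku\otimes U-U\otimes U,\nabla e^+_\alpha\ra .
\]
The last expression does not depend on $k\ge j_++3$. The covariance of $M$ is $2\Lambda P+2\Lambda(1-P)=2\Lambda$, and \eqref{Nb} follows from (b), \eqref{loc} and \eqref{U}.

By (a), $N_\alpha=\lim_k\la S_k\tilde u\otimes S_k\tilde u,\nabla e^+_\alpha\ra$. We substitute $\tilde u=\Syn(X)$; for fixed $k$ the double series converges absolutely in $L^2(\Omega)$. Finally, $\sum_\beta T^k_{\alpha\beta\beta}=0$, because $\sum_\beta S_ke^-_\beta\otimes S_ke^-_\beta=c_k\mathrm{Id}$ is constant. This proves \eqref{N}.
\end{proof}

\subsection{The weighted entropy}

Let $m\ge1$ be an integer. Put $L:=2^{15m}$ and $L_j:=L\vee2^{-j}$, and define
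\[
w_\alpha:=\omega_j\rho_j(x_\alpha),\qquad\rho_j(x):=\frac{L^2L_j}{(L_j+|x|)^3},\qquad
\omega_j:=\begin{cases}2^{(|j|-m)/2},&j<-m,\\1,&|j|\le m,\\2^{-7(j-m)/2},&j>m.\end{cases}
\]
We record three elementary properties. First, $\rho_j\le1$, and $w_\alpha\ge\frac18$ whenever $|j|\le m$ and $|x_\alpha|\le L$. Second, $\sum_n\rho_j(x_\alpha)\la x_\alpha\ra^{1/10}\lesssim4^jL^2L_j^{1/10}$, and summing over $j$ gives
\begin{equation}\label{W1}
\sum_\alpha w_\alpha(1+2^j)\la\alpha\ra^{1/10}\lesssim2^{35m}.
\end{equation}
Third,
\begin{equation}\label{lip}
|\rho_j(x)-\rho_j(y)|\lesssim\frac{|x-y|}{L_j}\Big(1+\frac{|x-y|}{L_j}\Big)^3\rho_j(y).
\end{equation}
Consequently, for any $\beta$ of level $j$,
\begin{equation}\label{W2}
\sum_{\alpha\text{ of level }j}(w_\alpha-w_\beta)_+\la n-n'\ra^{-10}\lesssim2^{-j}L^{-1}w_\beta .
\end{equation}

By \eqref{W1}, we can enumerate $\LL$ as $\alpha_1\prec\alpha_2\prec\cdots$ in such a way that the weights do not increase. Let $q_\alpha(t)$ be the conditional entropy of the coordinate $\alpha$. This is the expected relative entropy, with respect to $\NN$, of the conditional law of $X_\alpha(t)$ given $(X_\gamma(t))_{\gamma\prec\alpha}$. Set
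\[
\EE_m(t):=\sum_\alpha w_\alpha q_\alpha(t),\qquad\BB_m(t):=\sum_\alpha w_\alpha\lambda_j^{-1}\|b_\alpha(t)\|_2^2 .
\]

\begin{theorem}\label{key}
For any $c\in(0,2a)$ there are $m_0$ and $C_0$, depending only on $a,\nu,c$, such that the following holds for every tempered solution and every $m\ge m_0$.
\begin{itemize}
\item[\rm(1)] For $t\ge1$, we have $\EE_m(t)\lesssim_u2^{35m}$.
\item[\rm(2)] For any $K>0$ and $0\le s\le t$,
\[
\EE_m(t)\le e^{-c(t-s)}\EE_m(s)+C_0\int_s^te^{-c(t-r)}\BB_m(r)\,\dd r+C_{u,K}2^{-Km}.
\]
\end{itemize}
The constant $C_{u,K}$ is of the type allowed in $\lesssim_u$. In particular, it does not depend on $m$.
\end{theorem}

\section{Entropy estimates for finite blocks}\label{S3}

\subsection{A finite-dimensional inequality}

Let $S\ge a$ be a symmetric $d\times d$ matrix, and let $G$ be a polynomial vector field with $\diver G(y)=\la y,G(y)\ra$. Consider a process satisfying
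\[
\dd Y=(-SY+G(Y)+R)\,\dd t+\dd M
\]
on $[s,t]$. We assume that $M$ is a Brownian motion with covariance $2S$, that $R$ is progressively measurable with $\E\int_s^t|R|^2<\infty$, and that all moments of $Y$ are bounded. Let $\varphi_r$ be the logarithm of the density of $\law(Y(r))$ with respect to $\NN$. Define the relative entropy and the Fisher information
\[
\HH(r):=\E\varphi_r(Y(r)),\qquad\II(r):=\E|S^{1/2}\nabla\varphi_r(Y(r))|^2,
\]
with the value $+\infty$ when they are not defined.

\begin{lemma}\label{fd}
For any $\epsilon\in(0,1)$,
\begin{equation}\label{fd1}
\HH(t)+(1-\epsilon)\int_s^t\II\,\dd r\le\HH(s)+\frac1{2\epsilon}\int_s^t\E\big|S^{-1/2}\E[R\,|\,Y(r)]\big|^2\dd r .
\end{equation}
If $G=0$ and $s=t-1$, then also
\begin{equation}\label{fd2}
\HH(t)\le C_ad+\frac12\E|Y(t)|^2+\frac14\int_{t-1}^t\E|S^{-1/2}R|^2\dd r .
\end{equation}
\end{lemma}

\begin{proof}
Let $\zeta$ be an independent stationary solution of the equation with $G=R=0$. For $\theta>0$, put $Y^\theta:=e^{-\theta S}Y+(1-e^{-2\theta S})^{1/2}\zeta$. This process has drift $-SY^\theta+e^{-\theta S}(G(Y)+R)$ and the same noise covariance as $Y$. Its law is a Gaussian convolution, so $\varphi^\theta$ is smooth, $|\varphi^\theta|\le C(1+|y|^2)$ and $|\nabla\varphi^\theta|\le C(1+|y|)$. We may therefore test the Fokker--Planck equation with $\varphi^\theta$, which gives
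\[
\HH^\theta(t)+\int_s^t\II^\theta\,\dd r=\HH^\theta(s)+\int_s^t\E\big\la e^{-\theta S}(G(Y)+R),\nabla\varphi^\theta(Y^\theta)\big\ra\,\dd r .
\]
Since $\zeta$ is independent, $R$ can be replaced by $\E[R\,|\,Y(r)]$. Gaussian integration by parts gives $\E\la G(Y^\theta),\nabla\varphi^\theta(Y^\theta)\ra=0$. So $e^{-\theta S}G(Y)$ can be replaced by $e^{-\theta S}G(Y)-G(Y^\theta)$, which tends to $0$ in $L^2$ as $\theta\to0$. We apply Young's inequality to both terms, spending $\frac\epsilon2\II^\theta$ on each. Then \eqref{fd1} follows from $\HH^\theta(s)\le\HH(s)$ and the lower semicontinuity of $\HH$ and $\II$.

For \eqref{fd2}, let $Q(y,\cdot)$ be the time-one transition kernel of $\zeta$. By Girsanov's theorem in its entropy form \cite{F86}, the relative entropy of $\law(Y(t-1),Y(t))$ with respect to $\law(Y(t-1))\otimes Q$ is at most the last term in \eqref{fd2}. Moreover,
\[
\log\frac{\dd Q(y,\cdot)}{\dd\NN}(y')\le-\frac d2\log(1-e^{-2a})+\frac12|y'|^2 .
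\]
Adding the two bounds estimates the entropy with respect to $\law(Y(t-1))\otimes\NN$. This dominates the entropy of the second marginal.
\end{proof}

\subsection{Conditional entropies}

For a finite $J\subset\LL$, the block $X_J:=(X_\alpha)_{\alpha\in J}$ satisfies the assumptions of Lemma~\ref{fd} with $S=\Lambda_{JJ}$, $G=G^J$ and
\begin{equation}\label{R}
R^J_\alpha:=-\sum_{\beta\notin J}\Lambda_{\alpha\beta}X_\beta+\big(N_\alpha-G^J_\alpha(X_J)\big)+b_\alpha .
\end{equation}
It also satisfies them with $G=0$ and $R=R^J+G^J(X_J)$. We write $\varphi_J,\HH_J,\II_J$ for the corresponding quantities.

Let $J_N:=\{\alpha_1,\dots,\alpha_N\}$ and $v_N:=w_{\alpha_N}-w_{\alpha_{N+1}}\ge0$. Then
\begin{equation}\label{layer}
\sum_Nv_N\mathbb I_{\{\alpha\in J_N\}}=w_\alpha,\qquad\sum_Nv_N\mathbb I_{\{\alpha\in J_N,\ \beta\notin J_N\}}=(w_\alpha-w_\beta)_+ .
\end{equation}
The chain rule for entropy gives $\HH_{J_N}=\sum_{\alpha\in J_N}q_\alpha$. Hence $\EE_m=\sum_Nv_N\HH_{J_N}$. We define the weighted dissipation
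\[
\DD_m:=\sum_Nv_N\II_{J_N}.
\]

We use two classical facts about a probability measure on $\R$ with relative entropy $q$ with respect to $\NN$. Its quadratic Wasserstein distance to $\NN$ is at most $\sqrt{2q}$ \cite{T96}, and its relative Fisher information is at least $2q$ \cite{Gr75}. The first fact, applied to conditional laws, gives for any Lipschitz function $\Psi$
\begin{equation}\label{T}
\Big\|\E\big[\Psi(X_\beta)\,\big|\,(X_\gamma)_{\gamma\prec\beta}\big]-\int\Psi\,\dd\NN\Big\|_2\le\Lip(\Psi)\sqrt{2q_\beta}.
\end{equation}
For the second fact, let $\alpha=\alpha_{N'}$ with $N'\le N$. Since $\partial_\alpha\varphi_{J_{N'}}=\E[\partial_\alpha\varphi_{J_N}|X_{J_{N'}}]$, we have
\[
2q_\alpha\le\E|\partial_\alpha\varphi_{J_{N'}}|^2\le\E|\partial_\alpha\varphi_{J_N}|^2 .
\]
Together with \eqref{Lam} and \eqref{layer}, this yields
\begin{equation}\label{LSI}
2a\,\EE_m\le\DD_m,\qquad\sum_\beta w_\beta\lambda_iq_\beta\lesssim\DD_m .
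\end{equation}

\subsection{A priori bounds}

\begin{proposition}\label{apriori}
For $t\ge1$, we have $\EE_m(t)\lesssim_u2^{35m}$. If $\EE_m(s)<\infty$ for some $s\ge0$, then $\EE_m$ is bounded and $\DD_m$ is integrable on $[s,t]$ for every $t>s$.
\end{proposition}

\begin{proof}
We use Lemma~\ref{fd} with $G=0$. By \eqref{Lam}, \eqref{Nb} and the Cauchy--Schwarz inequality,
\[
\E|\Lambda_{JJ}^{-1/2}R|^2\lesssim_u\sum_{\alpha\in J}\Big(\la\alpha\ra^\delta+\frac{16^j}{\lambda_j}\sum_{\beta\notin J,\ i=j}\la n-n'\ra^{-10}\la\beta\ra^\delta\Big).
\]
Take $J=J_N$, multiply by $v_N$ and sum over $N$. By \eqref{layer}, \eqref{W2} and \eqref{W1}, the result is
\[
\lesssim_u\sum_\alpha w_\alpha(1+2^j)\la\alpha\ra^\delta\lesssim2^{35m}.
\]
Likewise, $\sum_Nv_N(|J_N|+\E|X_{J_N}|^2)\lesssim_u2^{35m}$. The two claims now follow from \eqref{fd2} and \eqref{fd1}, respectively.
\end{proof}

\section{Propagation of entropy}\label{S4}

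\subsection{The influence of the outside coordinates}

Define
\begin{gather*}
\pi_{\alpha\beta}:=4^{(i\wedge j)-j}\la2^{i\wedge j}(x_\alpha-x_\beta)\ra^{-10},\qquad\kappa_{ji}:=4^j\lambda_i^{-2}\,2^{(i\vee j)_+/5+|i-j|/10},\\
\Theta_{\alpha\beta}:=2^{m/2}\kappa_{ji}\pi_{\alpha\beta}+\mathbb I_{\{i=j\}}16^j\lambda_j^{-2}\la n-n'\ra^{-10}.
\end{gather*}
Direct integration and summation give
\begin{equation}\label{overlap}
\int\eta_\alpha\eta_\beta\,\dd x\lesssim2^{j-i}\pi_{\alpha\beta},\qquad\sum_{\beta\text{ of level }i}\pi_{\alpha\beta}\lesssim4^{i-j}.
\end{equation}

\begin{proposition}\label{closure}
Let $J=J_N$ and $\alpha\in J$. For any $K>0$, at each time,
\[
\lambda_j^{-1}\big\|\E[R^J_\alpha\,|\,X_J]\big\|_2^2\lesssim\sum_{\beta\notin J}\Theta_{\alpha\beta}\lambda_iq_\beta+\lambda_j^{-1}\|b_\alpha\|_2^2+C_{u,K}2^{-Km}\la\alpha\ra^{1/10}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the linear term.} If $\beta\notin J$, all elements of $J$ precede $\beta$. By \eqref{T}, $\|\E[X_\beta|X_J]\|_2\le\sqrt{2q_\beta}$. In view of \eqref{Lam} and the Cauchy--Schwarz inequality, the first term of \eqref{R} is accounted for by the second term of $\Theta_{\alpha\beta}$.

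\emph{Step 2: clipping.} By \eqref{N}, it remains to estimate, uniformly in large $k$, the conditional expectation of
\[
\sum_{\beta,\gamma}T^k_{\alpha\beta\gamma}(X_\beta X_\gamma-\delta_{\beta\gamma})-G^J_\alpha(X_J)=\sum_{\beta\notin J}\ \sum_{\gamma\preceq\beta}(2-\delta_{\beta\gamma})\,T^k_{\alpha\beta\gamma}(X_\beta X_\gamma-\delta_{\beta\gamma}).
\]
Let $V_\gamma:=2^{m/4+l_+/10}$, and let $\tau_\gamma$ be the nearest-point projection of $\R$ onto $[-V_\gamma,V_\gamma]$. We decompose
\[
X_\beta X_\gamma-\delta_{\beta\gamma}=Q_{\beta\gamma}+Q'_{\beta\gamma},\qquad Q_{\beta\gamma}:=X_\beta\tau_\gamma(X_\gamma)-\delta_{\beta\gamma}\int y\tau_\gamma(y)\,\NN(\dd y).
\]
By Lemma~\ref{lattice} and Chebyshev's inequality, $\|Q'_{\beta\gamma}\|_2\lesssim_uV_\gamma^{-p}\la\beta\ra^\delta\la\gamma\ra^\delta$ for any $p\ge1$. By \eqref{loc},
\begin{equation}\label{levelsum}
\sum_{\beta\text{ of level }i}\la\beta\ra^\delta|S_ke^-_\beta(x)|\lesssim2^{i\wedge0}\big(4^{|i|}\la x\ra\big)^\delta,\qquad0\le\delta\le1,
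\end{equation}
and $\int|\nabla e^+_\alpha|\la x\ra^{2\delta}\dd x\lesssim\lambda_j^{1/2}\la\alpha\ra^{2\delta}$. We sum first over the levels $i\le(j\vee l)+3$ and then over $l$. For small $\delta$, the sum over $l$ converges because of the factor $2^{-pl_+/10}$. We obtain
\[
\sum_{\beta,\gamma}|T^k_{\alpha\beta\gamma}|\,\|Q'_{\beta\gamma}\|_2\lesssim_u2^{-pm/4}\lambda_j^{1/2}\la\alpha\ra^{4\delta}.
\]
For large $p$ and small $\delta$, this gives the last term in the statement.

\emph{Step 3: the clipped terms.} Let $\beta\notin J$ and $\gamma\preceq\beta$. We condition first on all coordinates preceding $\beta$. If $\gamma\prec\beta$, the factor $\tau_\gamma(X_\gamma)$ is then known and bounded by $V_\gamma$, and we use \eqref{T} with $\Psi(y)=y$. If $\gamma=\beta$, we use \eqref{T} with $\Psi(y)=y\tau_\beta(y)$, which is $2V_\beta$-Lipschitz. In both cases,
\[
\|\E[Q_{\beta\gamma}\,|\,X_J]\|_2\le2V_\gamma\sqrt{2q_\beta}.
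\]
Only levels $l\le(i\vee j)+3$ contribute. Hence \eqref{loc}, \eqref{overlap}, and \eqref{levelsum} with $\delta=0$ give
\[
\lambda_j^{-1/2}\sum_\gamma V_\gamma|T^k_{\alpha\beta\gamma}|\lesssim2^{m/4}\,2^j\lambda_i^{-1/2}\,2^{(i\vee j)_+/10}\,2^{j-i}\pi_{\alpha\beta}.
\]
Within level $i$, the second bound in \eqref{overlap} yields
\[
\Big(\sum_{\beta\notin J\text{ of level }i}2^{j-i}\pi_{\alpha\beta}\sqrt{q_\beta}\Big)^2\lesssim\sum_{\beta\notin J\text{ of level }i}\pi_{\alpha\beta}q_\beta .
\]
Finally, we apply the Cauchy--Schwarz inequality in $i$ with the summable weight $2^{-|i-j|/10}$. This gives
\[
\lambda_j^{-1}\Big(\sum_{\beta\notin J}\sum_{\gamma\preceq\beta}|T^k_{\alpha\beta\gamma}|\,\|\E[Q_{\beta\gamma}|X_J]\|_2\Big)^2\lesssim\sum_{\beta\notin J}2^{m/2}\kappa_{ji}\pi_{\alpha\beta}\lambda_iq_\beta .\qedhere
\]
\end{proof}

\subsection{An estimate for the weights}

The small parameter of the proof comes from the next lemma.

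\begin{lemma}\label{schur}
For every $\beta\in\LL$, we have $\sum_\alpha(w_\alpha-w_\beta)_+\Theta_{\alpha\beta}\lesssim2^{-m/2}w_\beta$.
\end{lemma}

\begin{proof}
By \eqref{W2}, the second term of $\Theta$ contributes $\lesssim8^i\lambda_i^{-2}L^{-1}w_\beta\le L^{-1}w_\beta$. It therefore suffices to show that
\begin{equation}\label{goal}
\sum_j\kappa_{ji}\Gamma_j\lesssim2^{-m},\qquad\text{where}\quad\Gamma_j:=w_\beta^{-1}\sum_{\alpha\text{ of level }j}(w_\alpha-w_\beta)_+\pi_{\alpha\beta}.
\end{equation}

\emph{Step 1: two bounds on $\Gamma_j$.} Summation against $\pi_{\alpha\beta}$ over level $j$ is an average around $x_\beta$ at the scale $r:=2^{-(i\wedge j)}$. We claim that
\[
\sum_{\alpha\text{ of level }j}\rho_j(x_\alpha)\pi_{\alpha\beta}\lesssim\rho_{i\wedge j}(x_\beta).
\]
If $r\le L_j$, then $\rho_{i\wedge j}=\rho_j$ and the claim follows from \eqref{lip}. If $r>L_j$, the sum is always $\lesssim L^2r^{-2}$, since $\int\rho_j\lesssim L^2$. For $|x_\beta|\ge r$, splitting at $|x_\alpha|=|x_\beta|/2$ improves this to $L^2r^{-2}\la x_\beta/r\ra^{-10}+L^2L_j|x_\beta|^{-3}$. This proves the claim. Since $\rho_{i\wedge j}\le(L_{i\wedge j}/L_i)\rho_i$, we conclude that
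\begin{equation}\label{Ga}
\Gamma_j\lesssim\frac{\omega_j}{\omega_i}\,\frac{L_{i\wedge j}}{L_i}.
\end{equation}
Suppose next that $\omega_j\le\omega_i$ and $i\wedge j\ge-15m$. Then $\rho_i=\rho_j$ and $w_\alpha-w_\beta\le\omega_j(\rho_j(x_\alpha)-\rho_j(x_\beta))$. So \eqref{lip} gives
\begin{equation}\label{Gb}
\Gamma_j\lesssim\frac{\omega_j}{\omega_i}\,\frac{2^{-(i\wedge j)}}L .
\end{equation}

\emph{Step 2: the terms with $j\ge i$.} Here $\omega_j\le\omega_i$ and $\kappa_{ji}=\lambda_i^{-2}2^{-0.1i}2^{2.1j+0.2j_+}$. The sum $\sum_{j\ge i}\omega_j2^{2.1j+0.2j_+}$ is $\lesssim2^{2.3m}$ if $i\le m$, and $\lesssim\omega_i2^{2.3i}$ if $i>m$. We bound the contribution to \eqref{goal} in three ranges.
\begin{itemize}
\item If $i>m$, then \eqref{Ga} gives $2^{-4.1i+2.3i}\le2^{-1.8m}$.
\item If $-10m\le i\le m$, then $\omega_i\ge1$, and \eqref{Gb} gives $2^{2.3m}2^{-1.1i}L^{-1}\le2^{-1.7m}$.
\item If $i<-10m$, then \eqref{Ga} gives $2^{2.3m}2^{0.1|i|}2^{-(|i|-m)/2}\le2^{-1.2m}$.
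\end{itemize}

\emph{Step 3: the terms with $j<i$.} Here $\kappa_{ji}\lesssim2^{1.9j}2^{-3.7i_+}$. The quantity $2^{-3.7i_+}/\omega_i$ is always at most $1$, and it is at most $2^{-3.5m}$ when $i>m$.
\begin{itemize}
\item For $j<-m$, we have $\omega_jL_j/L_i\le2^{1.5(|j|-m)}$. By \eqref{Ga}, these terms contribute $\lesssim\sum_{j<-m}2^{-1.9|j|+1.5(|j|-m)}\lesssim2^{-1.9m}$.
\item For $-m\le j<i\le m$, we have $\omega_j=\omega_i=1$. By \eqref{Gb}, these terms contribute $\lesssim2^mL^{-1}$.
\item For $-m\le j<i$ and $i>m$, we have $L_j=L_i$. By \eqref{Ga}, these terms contribute $\lesssim2^{-3.5m}\sum_j\omega_j2^{1.9j}\lesssim2^{-1.6m}$.
\end{itemize}
This proves \eqref{goal}.
\end{proof}

\subsection{Proof of Theorem \ref{key}}

Assertion (1) is contained in Proposition~\ref{apriori}. For (2), we may assume that $\EE_m(s)<\infty$. Choose $\epsilon$ so that $2a(1-2\epsilon)=c$. We apply \eqref{fd1} to each block $J_N$ with $G=G^{J_N}$, multiply by $v_N$ and sum. By \eqref{Lam}, Proposition~\ref{closure}, \eqref{layer} and \eqref{W1},
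\begin{multline*}
\EE_m(t)+(1-\epsilon)\int_s^t\DD_m\,\dd r\le\EE_m(s)\\+\frac C\epsilon\int_s^t\Big(\sum_{\alpha,\beta}(w_\alpha-w_\beta)_+\Theta_{\alpha\beta}\lambda_iq_\beta+\BB_m+C_{u,K}2^{(35-K)m}\Big)\dd r,
\end{multline*}
where $C$ depends only on $a,\nu$. By Lemma~\ref{schur} and \eqref{LSI}, the double sum is $\lesssim2^{-m/2}\DD_m$. For $m\ge m_0(a,\nu,c)$, its contribution is at most $\epsilon\int_s^t\DD_m$. This integral is finite by Proposition~\ref{apriori}, so we can move it to the left-hand side. Using $\DD_m\ge2a\EE_m$ and renaming $K$, we get
\[
\EE_m(t)+c\int_s^t\EE_m\,\dd r\le\EE_m(s)+\int_s^t\big(C_0\BB_m+C_{u,K}2^{-Km}\big)\dd r .
\]
The same inequality holds on every subinterval of $[s,t]$, and Gronwall's lemma gives (2). \qed

\section{Proof of the Main Theorem}\label{S5}

Let $\bar u$ be the solution with $h=0$ and $\law(\bar u(t))=\mu$ provided by Proposition~\ref{exist}, and let $\bar W$ be its noise.

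By (a), the law of $F(t)$ is determined by that of $u(t)$. Hence a tempered solution whose law does not depend on $t$ is uniformly tempered. We also note that, for any finite $J\subset\LL$ and all large $m$, the set $J$ is contained in the initial segment $\{w_\alpha\ge\frac18\}$. Therefore
\begin{equation}\label{block}
\HH_J(t)\le8\,\EE_m(t).
\end{equation}

\subsection{Convergence to the Gibbs measure}

Let $h=0$, and let $u$ be uniformly tempered. Fix $0<c<c'<a$. By \eqref{Nb} and \eqref{W1}, $\BB_m(r)\lesssim_u2^{35m}(1+r)^2e^{-2ar}$. Theorem~\ref{key}, with $s=1$ and rate $2c'$, gives
\[
\EE_m(t)\lesssim_u2^{35m}e^{-2c't}+2^{-Km},\qquad t\ge1,\ m\ge m_0 .
\]
Take $m=m_0+\lceil\epsilon t\rceil$, first with $\epsilon$ small and then with $K$ large. This yields $\EE_m(t)\lesssim_ue^{-2ct}$.

We now couple $X(t)$ with a sequence $X'$ of law $\NN$ one coordinate at a time, in the order $\prec$. At each step we use the optimal coupling of the conditional law with $\NN$, as in \cite{T96}. Then $\E|X_\alpha-X'_\alpha|^2\le2q_\alpha$, and by the Cauchy--Schwarz inequality
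\[
\E\|\Syn(X(t))-\Syn(X')\|_\XX^2\le2\,\EE_m(t)\sum_\alpha w_\alpha^{-1}\|e^-_\alpha\|_\XX^2 .
\]
Uniformly in $m$, we have $w_\alpha\gtrsim2^{-7j/2}\la x_\alpha\ra^{-3}$ for $j\ge0$ and $w_\alpha\gtrsim2^{3j/2}\la n\ra^{-3}$ for $j<0$. By \eqref{Xnorm}, the last sum is therefore $\lesssim\sum_j2^{-|j|/2}$.

Since $\law(\Syn(X'))=\mu$ and $\E\|U(t)\|_\XX\lesssim_u(1+t)e^{-at}$, assertion (ii) follows. For $t\le1$ it is just a moment bound. In particular, $\mu$ is the only stationary measure when $h=0$.

\subsection{Absolute continuity of stationary measures}

\begin{proposition}\label{ac}
Every stationary measure $\mu'$ of \eqref{NS} is absolutely continuous with respect to $\mu$.
\end{proposition}

\begin{proof}
Let $u$ be a tempered solution with $\law(u(t))=\mu'$ for all $t$. We have $w_\alpha\le1+2^{-j/2}$. By \eqref{frame} and Hardy's inequality,
\[
\sum_\alpha w_\alpha\lambda_j^{-1}\la h,e^+_\alpha\ra^2\lesssim\|h\|^2+\||\nabla|^{-1/4}h\|^2\lesssim\|\la x\ra^{1/4}h\|^2 .
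\]
The contribution of $b^U$ to $\BB_m(t)$ tends to zero as $t\to\infty$. Theorem~\ref{key} thus gives $\limsup_{t\to\infty}\EE_m(t)\le C$, with $C$ independent of $m\ge m_0$.

By Lemma~\ref{lattice}, the laws of $X(t)$ are tight in $\R^\LL$. Let $\mu''$ be a limit point as $t\to\infty$. By \eqref{block} and lower semicontinuity, all finite-dimensional marginals of $\mu''$ have relative entropy at most $8C$. Hence $\mu''\ll\NN$. The series $\Syn(X(t))$ converges in $L^1(\Omega;\XX)$ uniformly in $t$, and $U(t)\to0$. Therefore $\mu'=\Syn_*\mu''\ll\Syn_*\NN=\mu$.
\end{proof}

\subsection{Solutions with absolutely continuous initial law}

Definition~\ref{def} and Theorem~\ref{key} are local in time, so they also apply on finite intervals. The class of tempered solutions is preserved by three operations: shifting time, multiplying $\PP$ by a bounded $\mathscr F_0$-measurable density, and choosing at time $0$ between two solutions with an independent coin. Set
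\[
\mathcal M_t:=\exp\Big(\frac{\la\bar W(t),h\ra}{\sqrt2}-\frac{t\|h\|^2}4\Big).
\]

\begin{proposition}\label{law}
Let $u$ be a tempered solution of \eqref{NS} with $\law(u(0))=f\mu$. On $[0,T]$, it has the same finite-dimensional distributions as $\bar u$ under $f(\bar u(0))\mathcal M_T\PP$. If $f\in L^2(\mu)$ is a probability density, such a solution exists on $[0,\infty)$.
\end{proposition}

\begin{proof}
\emph{Step 1: $h=0$ and $f=1$.} We take $U=0$. Then $\EE_m(0)=0$ and $\BB_m=0$, so Theorem~\ref{key} gives $\EE_m(t)\to0$ as $m\to\infty$. By \eqref{block}, $\law(X(t))=\NN$, and hence $\law(u(t))=\mu$.

\emph{Step 2: $h=0$ and $f\le B$, where $B>1$.} With probability $1/B$, run $u$. Otherwise, run $\bar u$ under the density $(B-f(\bar u(0)))/(B-1)$. The result is a tempered solution with initial law $\mu$, so by Step~1 it has law $\mu$ at time $t$. For bounded $g$, let $P_tg(v):=\E[g(\bar u(t))\,|\,\bar u(0)=v]$. Subtracting the contribution of $\bar u$, we find
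\begin{equation}\label{marg}
\E g(u(t))=\int f\,P_tg\,\dd\mu .
\end{equation}
In particular, $\law(u(s))\le B\mu$ for all $s$. Following the classical argument of \cite{SV79}, we apply \eqref{marg} to $u(s+\cdot)$ under an arbitrary bounded $\mathscr F_s$-measurable density. This gives
\[
\E[g(u(s+t))\,|\,\mathscr F_s]=P_tg(u(s)).
\]
The same identity holds for $\bar u$, and the claim follows. For unbounded $f$, we condition on $\{f(u(0))\le B\}$ and let $B\to\infty$.

\emph{Step 3: general $h$.} By Girsanov's theorem, $W^h(t):=W(t)+th/\sqrt2$ is a cylindrical Wiener process on $[0,T]$ under a measure $\mathbb Q$. The density of $\mathbb Q$ has all moments, and $\mathbb Q=\PP$ on $\mathscr F_0$. By H\"older's inequality, $u$ is a tempered solution under $\mathbb Q$, with zero force and noise $W^h$. Since $\VV$ is dense in $H$, condition (c) determines $W^h$ from $u$. The claim now follows from Step~2 and the formula
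\[
\frac{\dd\PP}{\dd\mathbb Q}=\exp\Big(\frac{\la W^h(T),h\ra}{\sqrt2}-\frac{T\|h\|^2}4\Big).
\]
Conversely, let $f\in L^2(\mu)$. The same reasoning shows that $\bar u$ is a tempered solution with force $h$ on $[0,T]$ under $f(\bar u(0))\mathcal M_T\PP$. These measures are consistent in $T$, so they define a measure on the path space used in the Appendix.
\end{proof}

\subsection{Mixing for the forced system}

By Proposition~\ref{law}, a solution with initial density $f$ has at time $t$ the density $\mathcal P_tf$ given by
\[
\int g\,\mathcal P_tf\,\dd\mu=\E\big[f(\bar u(0))\,\mathcal M_t\,g(\bar u(t))\big].
\]
The operators $\mathcal P_t$ are positive and preserve mass in $L^1(\mu)$. Restarting a solution shows that they form a semigroup. In this subsection, $|\cdot|_p$ is the norm of $L^p(\mu)$. We use a version of the Harris argument of \cite{HM11}.

\emph{Step 1: a bound in $L^2$.} Choose $t_0$ with $e^{-at_0}\le\frac13$. By H\"older's inequality and \eqref{hyper},
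\[
\Big|\int g\,\mathcal P_{t_0}f\,\dd\mu\Big|\le\|\mathcal M_{t_0}\|_9\Big(\E|f(\bar u(0))g(\bar u(t_0))|^{9/8}\Big)^{8/9}\le C|f|_{3/2}|g|_{3/2}.
\]
Hence $|\mathcal P_{t_0}f|_2\le C|f|_1^{1/3}|f|_2^{2/3}\le\frac12|f|_2+\frac B2|f|_1$ for some $B\ge1$. Iterating, we obtain
\begin{equation}\label{LY}
|\mathcal P_{kt_0}f|_2\le2^{-k}|f|_2+B|f|_1 .
\end{equation}

\emph{Step 2: overlap.} Fix $t_1=kt_0$ with $k\ge2$ and $64Be^{-at_1}\le1$, and write $\mathcal P:=\mathcal P_{t_1}$. Let $f$ be a probability density with $|f|_2\le8B$, and let $O\subset\XX$ satisfy $\mu(O)\ge\frac14$. By \eqref{gap} and the Cauchy--Schwarz inequality,
\[
\frac1{64}\le\Big(\E\big[f(\bar u(0))\,\mathbb I_O(\bar u(t_1))\big]\Big)^2\le e^{t_1\|h\|^2/2}\int_O\mathcal Pf\,\dd\mu .
\]
It follows that $\mathcal Pf\ge\sigma:=e^{-t_1\|h\|^2/2}/64$ outside a set of measure less than $\frac14$.

Now let $g\ne0$ have mean zero and satisfy $|g|_2\le4B|g|_1$. The previous bound applies to both densities $2g_\pm/|g|_1$. Their images overlap by at least $\sigma/2$, so
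\begin{equation}\label{doeblin}
|\mathcal Pg|_1\le(1-\sigma/2)|g|_1 .
\end{equation}

\emph{Step 3: contraction.} Put $\theta:=\sigma/(4B)$ and $|g|_*:=|g|_1+\theta|g|_2$, and let $g$ have mean zero. If $|g|_2\le4B|g|_1$, then \eqref{LY} and \eqref{doeblin} give $|\mathcal Pg|_*\le(1-\sigma/4)|g|_*$. Otherwise, \eqref{LY} gives
\[
|\mathcal Pg|_*\le|g|_1+\frac\theta2|g|_2\le\Big(1-\frac\theta{2(1+\theta)}\Big)|g|_* .
\]
So $\mathcal P$ is a strict contraction on the mean-zero functions in $L^2(\mu)$. Consequently, it fixes a probability density $f_h\in L^2(\mu)$, and $|\mathcal P^kf-f_h|_1\le Ce^{-ck}|f|_2$ for all probability densities $f\in L^2(\mu)$.

Since $\mathcal P$ does not expand the $L^1$ norm, $\mathcal P^kf\to f_h$ in $L^1(\mu)$ for every probability density $f$. Thus $f_h$ is the only probability density fixed by $\mathcal P$. The density $\mathcal P_tf_h$ is also fixed by $\mathcal P$, so it equals $f_h$.

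\emph{Step 4: conclusion.} By Proposition~\ref{law}, the measure $\mu_h:=f_h\mu$ is stationary and (iii) holds. By Propositions~\ref{ac} and~\ref{law}, any stationary measure has a density fixed by $\mathcal P$, so it equals $\mu_h$.

Finally, let $O:=\{f_h=0\}$. Stationarity and $\mathcal M_t>0$ give $\E[f_h(\bar u(0))\mathbb I_O(\bar u(t))]=0$. Letting $t\to\infty$ in \eqref{gap}, we get $\mu(O)=0$. Hence $\mu_h$ is equivalent to $\mu$, which completes the proof of (i). \qed

\appendix
\section{The stationary solution}

The construction is the Galerkin argument of \cite{AC90}, carried out in the lattice coordinates.

\begin{proposition}\label{exist}
For $h=0$, there is a tempered solution $\bar u$ with $\law(\bar u(t))=\mu$ for all $t\ge0$. It satisfies
\begin{align}
\big|\E f(\bar u(0))g(\bar u(t))\big|&\le\|f\|_{L^r(\mu)}\|g\|_{L^r(\mu)},\qquad r=1+e^{-at},\label{hyper}\\
\big|\operatorname{Cov}\big(f(\bar u(0)),g(\bar u(t))\big)\big|&\le e^{-at}\|f\|_{L^2(\mu)}\|g\|_{L^2(\mu)}.\label{gap}
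\end{align}
\end{proposition}

\begin{proof}
\emph{Step 1: the Wick square.} Let $y$ have law $\NN$, and put $v:=\Syn(y)$. The field $S_kv\otimes S_kv-c_k\mathrm{Id}$ belongs to the second Wiener chaos. By Wick's formula and dominated convergence, it has a limit $\mathbf F(y)$ in the sense of (a), and for $k\ge0$
\[
\E|S_k\mathbf F(x)|^2\lesssim\iint_{|\xi+\xi'|\le2^{k+1}}\la\xi\ra^{-2}\la\xi'\ra^{-2}\,\dd\xi\,\dd\xi'\lesssim(1+k)^2 .
\]
Also $\E|S_kv(x)|^2\lesssim1+k$. All moments are comparable in a fixed chaos, so (a) and (b) hold for any process with marginal law $\mu$. So does (d), because $S_{-k}v\to0$.

The variable $G_\alpha(y):=\la\mathbf F(y),\nabla e^+_\alpha\ra$ lies in the second chaos and has kernel $(T_{\alpha\beta\gamma})_{\beta,\gamma}$. Hence $G^J_\alpha=\E[G_\alpha|y_J]$, and $G^J_\alpha\to G_\alpha$ in every $L^p(\NN)$, $p<\infty$, as $J\uparrow\LL$.

\emph{Step 2: finite systems.} For finite $J$, consider
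\[
\dd Y=(-\Lambda_{JJ}Y+G^J(Y))\,\dd t+\dd M_J,\qquad\law(Y(0))=\NN .
\]
By Lemma~\ref{liouville}, its solutions are global, and the flow of $G^J$ is complete and preserves $\NN$. Since $\Lambda_{JJ}\ge a$, the Ornstein--Uhlenbeck semigroup of the linear part has spectral gap at least $a$. By Nelson's theorem \cite{Ne73}, it is a contraction from $L^p(\NN)$ to $L^{p'}(\NN)$ whenever $p'-1\le e^{2at}(p-1)$.

The flow of $G^J$ acts isometrically on all these spaces and preserves means. So the Lie--Trotter products of the two evolutions preserve $\NN$ and satisfy the same two bounds. These products converge in law to $Y$. Hence $\law(Y(t))=\NN$, and $Y$ satisfies the analogues of \eqref{hyper} and \eqref{gap}.

\emph{Step 3: the limit.} The drift of each coordinate is bounded in every $L^p(\Omega)$, uniformly in $J$ and $t$. The processes, extended by zero outside $J$, are therefore tight in $C(\R_+;\R^\LL)$. Let $X$ be a limit point as $J\uparrow\LL$. Then $\law(X(t))=\NN$.

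By Step~1, the drifts are approximated in $L^2(\NN)$, uniformly in large $J$, by fixed polynomials in finitely many coordinates. We can thus pass to the limit and obtain
\[
\dd X=(-\Lambda X+G(X))\,\dd t+\dd M,
\]
where $M$ is a Brownian motion with covariance $2\Lambda$ in the filtration of $X$. The two inequalities pass to the limit for bounded continuous cylindrical functions, and they extend to general functions by density.

Set $\bar u:=\Syn(X)$. For $\phi\in\VV$, multiply the equation for $X_\alpha$ by $\la e^-_\alpha,\phi\ra$ and sum over $\alpha$. Since $\sum_\alpha\la e^-_\alpha,\phi\ra e^+_\alpha=\phi$, we obtain (c) with
\[
\sqrt2\la\bar W,\phi\ra:=\sum_\alpha\la e^-_\alpha,\phi\ra M_\alpha .
\]
By \eqref{frame}, this Brownian motion has variance $2t\|\phi\|^2$. Hence $\bar W$ is a cylindrical Wiener process in $H$.
\end{proof}

\begin{thebibliography}{DHYZ25}
\bibitem[AC90]{AC90} S.~Albeverio and A.-B.~Cruzeiro. Global flows with invariant (Gibbs) measures for Euler and Navier--Stokes two dimensional fluids. \emph{Comm. Math. Phys.} 129, 1990.
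\bibitem[AF04]{AF04} S.~Albeverio and B.~Ferrario. Uniqueness of solutions of the stochastic Navier--Stokes equation with invariant measure given by the enstrophy. \emph{Ann. Probab.} 32, 2004.
\bibitem[BCK14]{BCK14} Y.~Bakhtin, E.~Cator, and K.~Khanin. Space-time stationary solutions for the Burgers equation. \emph{J. Amer. Math. Soc.} 27, 2014.
\bibitem[BDW25]{BDW25} R.~Bauerschmidt, B.~Dagallier, and H.~Weber. Holley--Stroock uniqueness method for the $\varphi^4_2$ dynamics. arXiv:2504.08606.
\bibitem[BL06]{BL06} Z.~Brze\'zniak and Y.~Li. Asymptotic compactness and absorbing sets for 2D stochastic Navier--Stokes equations on some unbounded domains. \emph{Trans. Amer. Math. Soc.} 358, 2006.
\bibitem[BL19]{BL19} Y.~Bakhtin and L.~Li. Thermodynamic limit for directed polymers and stationary solutions of the Burgers equation. \emph{Comm. Pure Appl. Math.} 72, 2019.
\bibitem[DD02]{DD02} G.~Da Prato and A.~Debussche. Two-dimensional Navier--Stokes equations driven by a space-time white noise. \emph{J. Funct. Anal.} 196, 2002.
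\bibitem[Deb03]{D03} A.~Debussche. The 2D-Navier--Stokes equations perturbed by a delta correlated noise. In \emph{Probabilistic Methods in Fluids}, World Scientific, 2003.
\bibitem[DGR21]{DGR21} A.~Dunlap, C.~Graham, and L.~Ryzhik. Stationary solutions to the stochastic Burgers equation on the line. \emph{Comm. Math. Phys.} 382, 2021.
\bibitem[DHYZ25]{DHYZ25} P.~Duch, M.~Hairer, J.~Yi, and W.~Zhao. Ergodicity of infinite volume $\Phi^4_3$ at high temperature. Preprint, 2025.
\bibitem[FFL94]{FFL94} J.~Fritz, T.~Funaki, and J.~L.~Lebowitz. Stationary states of random Hamiltonian systems. \emph{Probab. Theory Related Fields} 99, 1994.
\bibitem[FJ90]{FJ90} M.~Frazier and B.~Jawerth. A discrete transform and decompositions of distribution spaces. \emph{J. Funct. Anal.} 93, 1990.
\bibitem[F\"ol86]{F86} H.~F\"ollmer. Time reversal on Wiener space. In \emph{Lecture Notes in Math.} 1158, Springer, 1986.
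\bibitem[Fri82]{Fr82} J.~Fritz. Stationary measures of stochastic gradient systems, infinite lattice models. \emph{Z. Wahrsch. Verw. Gebiete} 59, 1982.
\bibitem[Gro75]{Gr75} L.~Gross. Logarithmic Sobolev inequalities. \emph{Amer. J. Math.} 97, 1975.
\bibitem[GT19]{GT20} M.~Gubinelli and M.~Turra. Hyperviscous stochastic Navier--Stokes equations with white noise invariant measure in two dimensions. arXiv:1912.06881.
\bibitem[HM06]{HM06} M.~Hairer and J.~C.~Mattingly. Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing. \emph{Ann. of Math.} 164, 2006.
\bibitem[HM11]{HM11} M.~Hairer and J.~C.~Mattingly. Yet another look at Harris' ergodic theorem for Markov chains. In \emph{Progr. Probab.} 63, Birkh\"auser, 2011.
\bibitem[HR23]{HR24} M.~Hairer and T.~Rosati. Global existence for perturbations of the 2D stochastic Navier--Stokes equations with space-time white noise. arXiv:2301.11059.
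\bibitem[HS77]{HS77} R.~Holley and D.~Stroock. In one and two dimensions, every stationary measure for a stochastic Ising model is a Gibbs state. \emph{Comm. Math. Phys.} 55, 1977.
\bibitem[KS12]{KS12} S.~Kuksin and A.~Shirikyan. \emph{Mathematics of Two-Dimensional Turbulence}. Cambridge University Press, 2012.
\bibitem[KS17]{KS17} S.~Kuksin and A.~Shirikyan. Rigorous results in space-periodic two-dimensional turbulence. arXiv:1712.09830.
\bibitem[Lac23]{La23} D.~Lacker. Hierarchies, entropy, and quantitative propagation of chaos for mean field diffusions. \emph{Probab. Math. Phys.} 4, 2023.
\bibitem[Nel73]{Ne73} E.~Nelson. The free Markoff field. \emph{J. Funct. Anal.} 12, 1973.
\bibitem[Ner19]{N22} V.~Nersesyan. Ergodicity for the randomly forced Navier--Stokes system in a two-dimensional unbounded domain. arXiv:1903.00420.
\bibitem[NZ24]{NZ24} V.~Nersesyan and M.~Zhao. Polynomial mixing for the white-forced Navier--Stokes system in the whole space. arXiv:2410.15727.
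\bibitem[RV96]{RV96} A.~F.~Ram\'irez and S.~R.~S.~Varadhan. Relative entropy and mixing properties of interacting particle systems. \emph{J. Math. Kyoto Univ.} 36, 1996.
\bibitem[SV79]{SV79} D.~W.~Stroock and S.~R.~S.~Varadhan. \emph{Multidimensional Diffusion Processes}. Springer, 1979.
\bibitem[Tal96]{T96} M.~Talagrand. Transportation cost for Gaussian and other product measures. \emph{Geom. Funct. Anal.} 6, 1996.
\bibitem[Zha26]{Z26} M.~Zhao. Polynomial mixing for infinite-energy solutions of the white-forced Navier--Stokes equation in an infinite pipe. arXiv:2610.15216.
\bibitem[ZZ17]{ZZ17} R.~Zhu and X.~Zhu. Strong-Feller property for Navier--Stokes equations driven by space-time white noise. arXiv:1709.09306.
\end{thebibliography}
\end{document}
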